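# LEFT CELLS IN AFFINE WEYL GROUPS OF CLASSICAL TYPE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that any left cell in an affine Weyl group of classical type is equivalent to one which meets a finite parabolic subgroup. We classify these left cells by pairs of noncrossing matchings, and we find the number of cells in each class from a unitriangular system of equations. For finite two-sided cells we solve the same problem in all types, and this determines their based rings.

## INTRODUCTION

**0.1.** Let $G$ be a connected almost simple group over $\mathbf C$ with maximal torus $T$ and Weyl group $W_0$. Let $W=W_0\ltimes X$, where $X=\mathrm{Hom}(T,\mathbf C^*)$. Then $W=W_a\rtimes\Omega$, where $W_a$ is an affine Weyl group and $\Omega$ is the group of elements of length $0$. Let $J=\oplus_{\mathbf c}J_{\mathbf c}$ be the asymptotic ring of $W$, with basis $t_w$ ($w\in W$). By [L89] a two-sided cell $\mathbf c$ corresponds to the class of a unipotent element $u\in G$. Let $F$ be a maximal reductive subgroup of $Z_G(u)$ and let $A=F/F^0$.

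Lusztig conjectured in [L89] that $J_{\mathbf c}\cong K_F(Y\times Y)$ for a finite $F$-set $Y$. This was proved in [BO] with central extensions of the stabilizers allowed, and by [BDD] such extensions do occur. The orbits in $Y$ are the left cells in $\mathbf c$. These results leave open which kinds of orbit occur, and how often.

For a left cell $\Gamma$ with distinguished involution $d$ we set $t_\Gamma=t_d$. We call $\Gamma,\Gamma'$ *equivalent* if $t_zt_{z^{-1}}=t_{\Gamma'}$ and $t_{z^{-1}}t_z=t_\Gamma$ for some $z$. This means that their orbits, with the central extensions, are isomorphic. It implies that their $W$-graphs are isomorphic. The problem is to classify the left cells up to equivalence and to count those in each class.

For finite Weyl groups the answer is given by the constructible representations [L86], [L87], [BFO]. In the affine case the based ring has been described in type $\tilde A_n$ [X02], in rank two and for the lowest cell [X94], and for some further cells [QX], [P26]. A conjectural approach to $Y$ is given in [L17]. Hoang [H] constructed a model of $Y$ for classical groups when $u$ has at most four Jordan blocks. We know of no general classification outside type $\tilde A_n$.

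**Theorem 0.2.** *Assume that*

(a) *$W_a$ is of type $\tilde B_n,\tilde C_n$ or $\tilde D_n$ and $\mathbf c$ is arbitrary, or*

(b) *$G$ is adjoint of any type and $F^0$ is simply connected (for example, $\mathbf c$ is finite).*

*Then any left cell in $\mathbf c$ is equivalent to one which meets a finite standard parabolic subgroup of $W_a$.*

The classes are listed and counted in Theorem 5.1 for case (a), and in Theorem 3.2 for finite $\mathbf c$. The remaining cells in exceptional types are not treated. For infinite $\mathbf c$ we describe the orbits by left cells and do not write down their stabilizers and cocycles.

**0.3.** The counting rests on the idea of [L26]. There each constructible representation receives a distinguished constituent, called antispecial, so that the multiplicity matrix is unitriangular. The numbers of left cells are then recovered from dimensions. In §3 we use the antispecial representations themselves, and in §5 we construct analogues of them for $W$.

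The splitting of symbols in 4.4 comes from [L09]. The signs in 5.1 are those of the standard symbols of [LM]. Restrictions like those in Lemma 4.6 were studied for odd orthogonal groups in [W18].

## 1. Preliminaries

**1.1.** We use the basis $C_w$, the constants $h_{x,y,z}$, the function $a$ and the properties P1–P15 of [L03], which hold for equal parameters. They extend to $W_a\rtimes\Omega$ in the usual way. The structure constants of $J$ are $\geq0$. For the form in which the $t_w$ are orthonormal we have
$$(t_xt_y,t_z)=(t_y,t_{x^{-1}}t_z)=(t_x,t_zt_{y^{-1}}).$$
Let $\phi:\mathbf C[W]\to J\otimes\mathbf C$ be the homomorphism $C_w^\dagger\mapsto\sum h_{w,d,z}(1)t_z$, the sum being over distinguished $d$ and over $z$ with $a(z)=a(d)$.

A *finite parabolic subgroup* is a group $W'=W_I\rtimes\Omega'$, with $W_I$ a finite standard parabolic subgroup of $W_a$ and $\Omega'\subset\Omega$ stabilizing $I$. Its asymptotic ring is a based subring of $J$. For a two-sided cell $\mathbf c'$ of $W'$ we identify the simple $J_{\mathbf c'}$-modules with the family of $\mathbf c'$. A left cell $\Gamma'$ of $W'$ carries a representation $[\Gamma']$.

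**1.2.** We recall the theorem of [BO]. There is a finite $F$-set $Y$ together with central extensions $\tilde F_p$ of the stabilizers $F_p$ by $\mathbf C^*$, compatible with conjugation. An *object* is a twisted equivariant vector bundle $V$ on $Y\times Y$. Its fibre $V_{p,p'}$ is a representation of the difference of the extensions $\tilde F_p,\tilde F_{p'}$ over $F_p\cap F_{p'}$. The product is
$$(VV')_{p,p''}=\oplus_{p'}V_{p,p'}\otimes V'_{p',p''}.$$
The Grothendieck ring is $J_{\mathbf c}$, the simple objects are the $t_w$, and $t_{w^{-1}}$ is the dual $t_w^*$. The unit objects of the orbits are the $t_\Gamma$.

For $V$ on $O\times O'$ ($O,O'$ orbits) and $p\in O$ we set $\delta(V)=\sum_{p'}\dim V_{p,p'}$. This is multiplicative, and $\delta(V^*)=\delta(V)$ if $O=O'$.

**1.3.** Let $s\in T$, let $u\in Z_G(s)$ be unipotent, and let $\psi$ be the Springer representation of the stabilizer $W_{0,s}$ attached to $(u,\rho)$. By [K83] the modules $M(u,s,\rho)=\mathrm{Ind}_{W_{0,s}\ltimes X}^W(\psi\otimes s)$ are the simple $W$-modules. We say that $M=M(u,s,\rho)$ is *attached to* the cell $\mathbf c$ of $u$.

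By [L89] (see also [R02]) we have $a(\mathbf c)=\dim\mathcal B_u$, and these $M$ correspond bijectively to the simple $J_{\mathbf c}$-modules $E_M$. The module $\phi^*E_M$ has the same composition factors as $\mathrm{Hom}(\rho,H^*(\mathcal B_u^s))$. These are $M$, once, and modules attached to cells with smaller $a$-value. We extend $M\mapsto E_M$ to direct sums.

**Lemma 1.4.** *Let $\mathbf c'$ be a two-sided cell of $W'$ with $a(\mathbf c')=a(\mathbf c)$, let $\sigma$ be in its family, and let $M$ be attached to $\mathbf c$. If $\sigma$ occurs in $M$ then $\mathbf c'\subset\mathbf c$. If $\mathbf c'\subset\mathbf c$ then $[M:\sigma]=[E_M:\sigma]$, the second multiplicity being over $J_{\mathbf c'}$.*

Some $C_w^\dagger$ with $w\in\mathbf c'$ is nonzero on $\sigma$. If it is nonzero on a $J_{\mathbf c_1}$-module then $\mathbf c_1\leq_{LR}w$, so that $a(\mathbf c_1)>a(\mathbf c')$ or $\mathbf c'\subset\mathbf c_1$. This proves the first assertion. It also shows that $\sigma$ occurs in no other composition factor of $\phi^*E_M$.

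Now let $\mathbf c'\subset\mathbf c$ and $e=\sum_{\Gamma'\subset\mathbf c'}t_{\Gamma'}$. By the formula for $\phi$, the space $eE_M$ is $W'$-stable and $W'$ acts on it through its own homomorphism $\phi$. By P10 we have $C_w^\dagger E_M\subset eE_M$ for $w\in\mathbf c'$. Hence $\sigma$ does not occur in $E_M/eE_M$. The lemma follows.

**Lemma 1.5.** *Let $\mathbf c'\subset\mathbf c$ and let $w$ satisfy $t_{\Gamma'}t_w\ne0$ for some $\Gamma'\subset\mathbf c'$. There exist $w_1\in\mathbf c'$ and $z\in\mathbf c$ such that $t_w=t_{w_1}t_z$ and such that the part of $t_zt_{z^{-1}}$ in $J_{\mathbf c'}$ is a single $t_d$, with $d$ distinguished.*

Write $w=w_1x$ with $w_1\in W'$ and $x$ of minimal length in $W'w$. Let $w'\in\mathbf c'$. By [L03, Ch. 9],
$$C_{w'}C_{w_1x}=\sum_{w_2\in W'}h_{w',w_1,w_2}C_{w_2x}+\text{terms in cosets of smaller minimal length}.$$
Moreover $w_2\sim_Lw_1$ in $W'$ implies $w_2x\sim_Lw_1x$. By the symmetry of the form in 1.1, the smaller cosets contribute nothing to $t_{w'}t_{w_1x}$. Since $a(w_2x)\geq a(w_2)$, we obtain

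(a) $t_{w'}t_{w_1x}=\sum_{w_2}(t_{w'}t_{w_1},t_{w_2})\,t_{w_2x}$ whenever $w_1x\in\mathbf c$.

In particular $w_1\in\mathbf c'$. Let $d\sim_Lw_1$ be distinguished and let $z=dx\in\mathbf c$. By (a), $t_{w'}t_z$ is $t_{w'x}$ if $w'\sim_Ld$, and is $0$ otherwise. Thus $t_{w_1}t_z=t_w$ and $(t_zt_{z^{-1}},t_{w'})=(t_z,t_{w'}t_z)=\delta_{w',d}$. The lemma follows.

## 2. Flat objects

**2.1.** Let $\mathfrak f$ be the Lie algebra of $F$. A *flat structure* on a union of orbits is a family of Lie algebra splittings $\mu_p:\mathfrak f\to\mathrm{Lie}\,\tilde F_p$ compatible with conjugation by $F$. One exists since $F_p$ is reductive. We may add to it any equivariant family of characters of $\mathfrak f$. Integrating $\mu_p$ over loops gives a character
$$\tau_p:\pi_1(F^0)\to\mathbf C^*,$$
the *twist* at $p$.

Choose flat structures on $O$ and $O'$; they may differ even if $O=O'$. The fibres of an object on $O\times O'$ are then $\mathfrak f$-modules. We call the object *flat* if $\mathfrak f$ acts on them as zero. Products, duals and summands of flat objects are flat.

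A flat object vanishes at $(p,p')$ unless $\tau_p=\tau_{p'}$. If $\tau_p=\tau_{p'}$, the splitting integrates to $F^0$. The flat objects on the orbit of $(p,p')$ are then the projective representations of $A_p\cap A_{p'}$ for a fixed cocycle. The squares of the dimensions of the simple ones add up to $|A_p\cap A_{p'}|$. Summing over the simple flat objects $V$ on $O\times O$, with the same structure on both factors, we get for $p\in O$:

(a) $\sum_V\delta(V)^2=|A_p|\cdot|\{p'\in O;\tau_{p'}=\tau_p\}|\leq|A|$.

**Lemma 2.2.** *Let $\mathbf c'\subset\mathbf c$ be a two-sided cell of $W'$ and let $Y'$ be the union of the orbits of its left cells. For some flat structure on $Y'$, all $t_w$ with $w\in\mathbf c'$ are flat.*

Start with any flat structure, and let $V,V'$ run over these $t_w$. The irreducible $\mathfrak f$-modules occurring in the $V_{p,p}$ form a finite set closed under taking constituents of tensor products. Their highest weights are therefore $0$.

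If $V_{p,p'}$ and $V'_{p,p'}$ are nonzero, then $V_{p,p'}\otimes (V'_{p,p'})^*$ lies in $(VV'^*)_{p,p}$. Hence $\mathfrak f$ acts on both by one and the same character $\chi(p,p')$. The pairs for which $\chi$ is defined form an $F$-stable equivalence relation, and $\chi(p,p')+\chi(p',p'')=\chi(p,p'')$.

Let $\chi(p)$ be the average of $\chi(p,p')$ over the class of $p$. Then $\chi(p,p')=\chi(p)-\chi(p')$, and it remains to correct $\mu_p$ by $\chi(p)$.

**2.3.** We fix such a flat structure for each $\mathbf c'$. We call $\mathbf c'$ *full* if
$$\sum_{w\in\Gamma'\cap\Gamma'^{-1}}\delta(t_w)^2\geq|A|$$
for each left cell $\Gamma'$ of $\mathbf c'$. In that case:

(a) the twist is constant on $Y'$, equal to an $A$-invariant character $\tau(\mathbf c')$;

(b) the simple flat objects on $Y'\times Y'$ are exactly the $t_w$, $w\in\mathbf c'$.

Indeed, 2.1(a) gives both assertions for each orbit separately. Any two orbits in $Y'$ are joined by some $t_w$ with $w\in\mathbf c'$, which is flat; this gives (a). A simple flat $V$ joining the same two orbits is a summand of $(Vt_{w^{-1}})t_w$, which gives (b).

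**Proposition 2.4.** *Let $\mathbf c'$ be full.*

(a) *If the orbit $O$ of a left cell $\Gamma\subset\mathbf c$ has a flat structure with twist $\tau(\mathbf c')$, then $\Gamma$ is equivalent to a left cell meeting $\mathbf c'$, by a flat $t_z$.*

(b) *Let $\mathbf c''$ be a full cell of another finite parabolic subgroup, with $\tau(\mathbf c'')=\tau(\mathbf c')$. For any $\sigma''$ in its family there is $\sigma'$ in the family of $\mathbf c'$ such that $[E:\sigma']=[E:\sigma'']$ for all finite dimensional $J_{\mathbf c}$-modules $E$.*

Since the twists agree, there is a flat $t_w$ on $Y'\times O$. Write $t_w=t_{w_1}t_z$ as in Lemma 1.5. Then $t_z$ is a summand of $t_{w_1^{-1}}t_w$, so it is flat. Hence $t_zt_{z^{-1}}$ is flat, and by 2.3(b) it lies in $J_{\mathbf c'}$. By Lemma 1.5 it equals $t_d$. It follows that $\delta(t_{z^{-1}}t_z)=1$, so that $t_{z^{-1}}t_z=t_\Gamma$. This proves (a).

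For (b), choose a left cell $\Gamma''$ of $\mathbf c''$ with $t_{\Gamma''}\sigma''\neq0$ and apply (a) to it. By 2.3(b), conjugation by $t_z$ maps $t_{\Gamma''}J_{\mathbf c''}t_{\Gamma''}$ onto $t_dJ_{\mathbf c'}t_d$. It carries a primitive idempotent belonging to $\sigma''$ to one belonging to some $\sigma'$. The two idempotents have the same rank on any $E$. The proposition follows.

## 3. Finite two-sided cells

**3.1.** In this section $G$ is adjoint. We use the main theorem of [L09]. It provides a finite parabolic subgroup $W'$ and a special representation $\sigma$ of $W'$ with two properties: truncated induction takes $\sigma$ to the Springer representation of $(u,1)$, and $f_\sigma=|A|$. Here $f_\sigma$ is the Schur element of $\sigma$ in the asymptotic ring. By Lemma 1.4 the cell $\mathbf c'$ of $\sigma$ lies in $\mathbf c$.

The representation $\sigma$ occurs once in each $[\Gamma']$, and
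$$\sum_{w\in\Gamma'\cap\Gamma'^{-1}}\mathrm{tr}(t_w,\sigma)^2=f_\sigma,$$
see [L84], [L87]. By the Perron–Frobenius theorem, $|\mathrm{tr}(t_w,\sigma)|\leq\delta(t_w)$. Hence $\mathbf c'$ is full.

If $F^0$ is simply connected, all twists are trivial. Theorem 0.2(b) now follows from Proposition 2.4(a).

We recall from [L26] that the constructible representations $[\sigma]$ of $\mathbf c'$ are indexed by the antispecial $\sigma$ in its family. The multiplicities $m(\sigma,\sigma')$ of $\sigma$ in $[\sigma']$ form a unitriangular matrix. Let $\mathcal G$ be the finite group of the family, and let $H_\sigma\subset\mathcal G$ be the subgroup attached to $[\sigma]$ in [L87].

**Theorem 3.2.** *Assume that $\mathbf c$ is finite.*

(a) *For each $\sigma$ in the family of $\mathbf c'$, exactly one simple $W$-module $M_\sigma$ attached to $\mathbf c$ contains $\sigma$.*

(b) *The equivalence classes of left cells in $\mathbf c$ are indexed by the antispecial $\sigma$. Their cardinals $N(\sigma)$ are the unique solution of*
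$$\sum_{\sigma'}m(\sigma,\sigma')N(\sigma')=\dim E_{M_\sigma}\qquad(\sigma\text{ antispecial}).$$

(c) *As a based ring, $J_{\mathbf c}\cong K_{\mathcal G}(Z\times Z)$, where $Z$ is the ordinary $\mathcal G$-set with $N(\sigma)$ orbits $\mathcal G/H_\sigma$ for each antispecial $\sigma$.*

Here $F$ is finite, so all objects are flat. By 2.3(b) we have $J_{\mathbf c'}=eJ_{\mathbf c}e$, with $e$ as in Lemma 1.4. By Proposition 2.4, each $t_\Gamma$ is equivalent to a summand of $e$. Thus $E\mapsto eE$ is a Morita equivalence, and (a) follows from Lemma 1.4.

By [BFO], $J_{\mathbf c'}$ is the convolution ring of the $\mathcal G$-set having one orbit $\mathcal G/H_\sigma$ for each left cell which carries $[\sigma]$. (For the exceptional families of $E_7,E_8$ it is a matrix ring over $\mathbf Z[\mathbf Z/2]$, see [O14], so the statement holds there too.) Hence two left cells of $\mathbf c'$ are equivalent exactly when they carry the same representation. The ring $J_{\mathbf c}$ is obtained from $J_{\mathbf c'}$ by repeating orbits, which proves (c).

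If $\Gamma$ is in the class $\sigma'$, then $t_\Gamma$ has rank $m(\sigma,\sigma')$ on $E_{M_\sigma}$. Summing over $\Gamma$ gives (b).

## 4. Types $\tilde B_n,\tilde C_n,\tilde D_n$

**4.1.** From now on $G$ is $SO_{2n+1}$, $Sp_{2n}$ or $SO_{2n}$. We set $(r_0,r_1)=(1,1),(1,0),(0,0)$ respectively. Then $W_a$ has type $\tilde C_n,\tilde B_n,\tilde D_n$.

Let $\hat W=D_\infty\wr S_n$. This is the Coxeter group of type $\tilde C_n$, and we give its generators $s_0,\dots,s_n$ the weights $r_0,1,\dots,1,r_1$. Generators of weight $0$ act as diagram automorphisms of $W_a$. In the first two cases $W=\hat W$. In the third, $W$ is the kernel of the character $\eta$ which is $-1$ on $s_0,s_n$ and $1$ on the other generators.

The left cells of $W_a,W,\hat W$ correspond bijectively. The two-sided cells $\mathbf c_\lambda$ of $\hat W$ are indexed by the Jordan types $\lambda=(\lambda_1\geq\lambda_2\geq\dots)$. Omitting $s_a$ gives a finite parabolic subgroup $B_a\times B_{n-a}$ of $\hat W$.

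**4.2.** We recall the left cells of $B_a$ when the special generator has weight $r\in\{0,1\}$; see [L86], [L03, Ch. 22].

An *$r$-sequence* is a sequence of integers $x_1\geq x_2\geq\dots$ with $x_k>x_{k+2}$ and with $x_k=-\lfloor(k+1-r)/2\rfloor$ for large $k$. A *double* is a pair $\{k,k+1\}$ with $x_k=x_{k+1}$. The other positions are *single*; there are $2p+r$ of them for some $p\geq 0$.

A *sign sequence* is a sequence $\ell_k=\pm1$ ($k\geq1$) such that, for large $k$, the sum $\ell_1+\dots+\ell_k$ is $1$ for odd $k$ and $0$ for even $k$. The *standard* one is $\ell_k=(-1)^{k-1}$. We say that $\ell$ is *adapted* to $x$ if the signs in each double are opposite. Set
$$\nu_k=|\{i\leq k;\ \ell_i=\ell_k\}|-r\,\delta_{\ell_k,1}.$$
If $\ell$ is adapted, the numbers $x_k+\nu_k$ with $\ell_k=\pm1$ are the parts of a partition $\alpha_\pm$. Let $\sigma(x,\ell)$ be the irreducible representation of $B_a$ indexed by $(\alpha_+,\alpha_-)$. Thus $x$ lists the entries of a symbol and $\ell$ specifies their rows.

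An *$r$-diagram* is a noncrossing perfect matching $\pi$ of the integers $\geq1-r$ in which $\{k,k+1\}$ is an arc for all large $k\equiv1-r\pmod2$. We say that $\ell$ *orients* $\pi$ if each arc joins opposite signs, where $\ell_0=-1$.

(a) For fixed $x$ the $\sigma(x,\ell)$ form a family, on which $f_\sigma$ is constant. Its $a$-value is $\sum_k(k-1)(x_k+\nu_k)$, computed for the standard $\ell$.

(b) The left cell representations in this family are the $[x,\pi]$, where $\pi$ contains all doubles of $x$. Here $[x,\pi]$ is the sum of the $2^p$ distinct $\sigma(x,\ell)$ such that $\ell$ orients $\pi$.

(c) Let $\{k,k+1\}$ be a double of $x$, and let $x^+$ be obtained by adding $1$ to $x_1,\dots,x_k$. A left cell of $B_a\times S_k$ carrying $[x,\pi]\boxtimes\mathrm{sgn}$ lies in a left cell of $B_{a+k}$ carrying $[x^+,\pi]$.

**4.3.** A part of $\lambda$ is *good* if it is odd ($G$ orthogonal) or even ($G$ symplectic). Zero parts are included. The positions of one good part form a *run*. The other positions are grouped into consecutive *bad pairs*. Define $y=y(\lambda)$ by
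$$y_k=\tfrac12(\lambda_k+r_0+r_1-1)-k\quad\text{in a run},$$
$$y_k=y_{k+1}=\tfrac12(\lambda_k+r_0+r_1)-k-1\quad\text{for a bad pair }\{k,k+1\}.$$
The difference $y_k-y_{k+1}$ is $0$ inside a bad pair, $1$ inside a run, and $\geq2$ otherwise.

The Springer correspondence [L84a] is as follows. A bipartition $(\alpha,\beta)$ is attached to $\lambda$ exactly when the numbers $\alpha_h-2h+r_0+r_1$ and $\beta_h-2h$ ($h\geq1$) are, together, the terms of $y$. The trivial local system corresponds to taking these terms alternately, beginning with $\alpha$.

**4.4.** Let $g$ be the number of distinct nonzero good parts, and let $R$ be the set of those with multiplicity $\geq2$. Given $\epsilon:R\to\{0,1\}$, we write each difference $y_k-y_{k+1}$ as $e^0_k+e^1_k$ in the following way.

- Inside a bad pair both terms are $0$.
- If the difference is $\geq2$ then $e^0_k=1$.
- Inside the run of $i\in R$ the terms are alternately $0+1$ and $1+0$, beginning with $e_k^{\epsilon(i)}=0$.
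- Inside the infinite run ($G$ symplectic), $e^0_k=0$ for even $k$ and $e_k^1=0$ for odd $k$.

Let $x^j$ be the $r_j$-sequence with successive differences $e^j_k$. Then $x^0+x^1=y$. The pair $(x^0,x^1)$ defines a two-sided cell $\mathbf c_\epsilon$ of a subgroup $\hat W_\epsilon=B_a\times B_{n-a}$.

Each finite run contributes two single positions in all to $x^0,x^1$, and the infinite run contributes one. Hence:

(a) each left cell of $\mathbf c_\epsilon$ carries a multiplicity free representation with $2^{g-r_0r_1}$ constituents.

**4.5.** Let $\ell=(\ell^0,\ell^1)$ be a pair of sign sequences *adapted to $\epsilon$*, that is, to $x^0$ and $x^1$. Set $\sigma_\epsilon(\ell)=\sigma(x^0,\ell^0)\boxtimes\sigma(x^1,\ell^1)$.

For $\kappa\in\{\pm1\}^2$ let $\gamma_\kappa$ be the partition whose parts are the $y_k+\nu_k^0+\nu^1_k$ with $(\ell^0_k,\ell^1_k)=\kappa$. We also regard $\kappa$ as a character of $D_\infty$, by its values on the two generators. Let $M_\ell$ be the simple $\hat W$-module induced from $\prod_\kappa D_\infty\wr S_{|\gamma_\kappa|}$, where the factor $\kappa$ acts by the character $\kappa$ and the partition $\gamma_\kappa$. It depends only on $\lambda$ and $\ell$. We show:

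(a) the constituents of $M_\ell|_W$ are attached to cells in $\mathbf c_\lambda$.

Let $\lambda^\pm$ consist of the $\lambda_k$ with $\ell^0_k\ell^1_k=\pm1$. Since $\ell$ is adapted, no bad pair is separated. Suppose that $k$ is the $k'$-th position in $\lambda^\pm$ and the $h$-th position with label $\kappa$. Then
$$\nu^0_k+\nu^1_k=2h+k-k'-r_0\delta_{\kappa^0,1}-r_1\delta_{\kappa^1,1}.$$
The labels $(1,-1)$ and $(-1,1)$ occur equally often. By 4.3, the bipartitions $(\gamma_{++},\gamma_{--})$ and $(\gamma_{+-},\gamma_{-+})$ are therefore attached to $\lambda^+$ and $\lambda^-$, in the two factors of the centralizer of an element $s\in T$ with $s^2=1$. (For $SO_{2n+1}$ the second factor is even orthogonal.) Now (a) follows from 1.3.

**Lemma 4.6.** *Let $\ell$ be adapted to some $\epsilon$, and let $\epsilon':R\to\{0,1\}$ be arbitrary. If $\ell$ is not adapted to $\epsilon'$, then $M_\ell$ contains no member of the family of $\mathbf c_{\epsilon'}$. If it is adapted, then $M_\ell$ contains exactly one member, $\sigma_{\epsilon'}(\ell)$, with multiplicity one.*

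By Mackey's formula, the multiplicity of $(\alpha^0_+,\alpha^0_-)\boxtimes(\alpha^1_+,\alpha^1_-)$ in $M_\ell$ is a sum of products of Littlewood–Richardson coefficients. One first splits each $\gamma_\kappa$ into $\gamma^0_\kappa,\gamma^1_\kappa$. One then forms $\alpha^j_\pm$ from the two $\gamma^j_\kappa$ with $\kappa^j=\pm1$.

Write $\gamma[m]$ for the sum of the first $m$ parts of $\gamma$. If $c^\gamma_{\beta,\beta'}\neq0$ then
$$\gamma[m]\leq\beta[m]+\beta'[m],\qquad\beta[m]+\beta'[m']\leq\gamma[m+m'].$$

Consider a nonzero term for a member of the family of $\mathbf c_{\epsilon'}$, whose sequences we denote by $x'^0,x'^1$. Fix $K$. Let $n_\kappa$ be the number of $k\leq K$ with label $\kappa$, and let $n^j_\pm$ be the number of $k\leq K$ with $\ell^j_k=\pm1$. Then
$$\sum_{k\leq K}(y_k+\nu^0_k+\nu^1_k)=\sum_\kappa\gamma_\kappa[n_\kappa]\leq\sum_{j,\kappa}\gamma^j_\kappa[n_\kappa]\leq\sum_{j,\pm}\alpha^j_\pm[n^j_\pm]\leq\sum_j\sum_{k\leq K}(x'^j_k+\nu^j_k).$$
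The last step holds because any $K$ terms of $x'^j$ add up to at most the first $K$ terms. Since $x'^0+x'^1=y$, we have equality throughout, for every $K$.

The last equality says that the $k$-th term of $x'^j$ is the next entry in the row $\ell^j_k$. Thus $\ell$ is adapted to $\epsilon'$ and the member is $\sigma_{\epsilon'}(\ell)$. The middle equality says that $\gamma^j_\kappa$ consists of the parts of $\alpha^j_{\kappa^j}$ in the positions labelled $\kappa$. The first says that $\gamma_\kappa=\gamma^0_\kappa+\gamma^1_\kappa$.

So there is at most one nonzero term. Its coefficients are those of a sum or of a union of two partitions, and these equal $1$. If $\ell$ is adapted to $\epsilon'$, this term is present. The lemma follows.

**4.7.** Let $\mathbf c\subset\mathbf c_\lambda$ be a two-sided cell of $W$. The pair of standard sign sequences is adapted to every $\epsilon$, and for it $M_\ell$ is the Springer representation of $(u,1)$. By 4.2(a), $a(\mathbf c_\epsilon)$ is its $b$-invariant $\dim\mathcal B_u$. Lemmas 1.4 and 4.6 give $\mathbf c_\epsilon\subset\mathbf c_\lambda$.

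Choose a two-sided cell $\mathbf c'_\epsilon$ of $W\cap\hat W_\epsilon$ inside $\mathbf c_\epsilon\cap\mathbf c$. This is possible since $\hat W=W\hat W_\epsilon$. We show:

(a) $\mathbf c'_\epsilon$ is full.

The order of $A$ is $2^{g-1}$, $2^g$, $2^{\max(g-1,0)}$ in the three cases. We have $|\Gamma'\cap\Gamma'^{-1}|=\dim\mathrm{End}[\Gamma']$. In the first two cases this equals $|A|$ by 4.4(a). In the third, the representation in 4.4(a) is induced from $[\Gamma']$, so $\dim\mathrm{End}[\Gamma']\geq 2^{g-1}$. Since $\delta(t_w)\geq1$, (a) follows.

**4.8.** We prove Theorem 0.2(a). The group $F^0$ is a product of symplectic groups and of the groups $SO(m_i)$, where $m_i$ is the multiplicity of the nonzero good part $i$.

Suppose first that $G=SO_{2n}$ and that $\lambda$ has just two odd parts, which are equal. Then $F$ is the product of $SO(2)$ with symplectic groups. Each orbit has a flat structure with any prescribed twist, and Proposition 2.4(a) applies. We now exclude this case.

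Each factor $SO(2)$ is then inverted by some element of $F$. So the $A$-invariant characters of $\pi_1(F^0)$ are those with values $\pm1$, and there are $2^{|R|}$ of them.

Any orbit has a flat structure with one of these twists. Indeed, on a factor $SO(m)$ with $m\geq3$, and on a factor $SO(2)$ inverted by $F_p$, the values of $\tau_p$ are already $\pm1$. On a factor $SO(2)$ centralized by $F_p$ we can make $\tau_p$ trivial by adding a character to $\mu_p$.

By 4.7(a) and Proposition 2.4(a), it is enough to show that $\epsilon\mapsto\tau(\mathbf c'_\epsilon)$ is injective, hence bijective.

Assume that $\epsilon,\epsilon'$ have the same twist and that $\epsilon(i)\neq\epsilon'(i)$. Let $k$ be the first position in the run of $i$ and let $j=\epsilon(i)$. Then $x^j_k=x^j_{k+1}$ but $x'^j_k>x'^j_{k+1}$. Let $\ell$ be the standard pair, and let $\tilde\ell$ be obtained from it by interchanging $\ell^j_k$ and $\ell^j_{k+1}$. Both are adapted to $\epsilon$, and $\sigma_\epsilon(\ell)=\sigma_\epsilon(\tilde\ell)$.

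Thus $M_\ell$ and $M_{\tilde\ell}$ contain a common member of the family of $\mathbf c'_\epsilon$. By Proposition 2.4(b) and Lemma 1.4, they contain a common member of the family of $\mathbf c'_{\epsilon'}$. By Lemma 4.6, $\sigma_{\epsilon'}(\tilde\ell)$ equals $\sigma_{\epsilon'}(\ell)$ or, when $G=SO_{2n}$, possibly $\sigma_{\epsilon'}(\ell)\otimes\eta$.

Whenever $x'^h_K>x'^h_{K+1}$, the partial sum $\ell_1^h+\dots+\ell^h_K$ is determined by the representation $\sigma_{\epsilon'}(\ell)$. Tensoring with $\eta$ changes its sign. The partial sums of $\ell$ and $\tilde\ell$ differ exactly at $(h,K)=(j,k)$. This rules out the first alternative.

In the second alternative $k$ must be odd, and $y_K=y_{K+1}$ for every other odd $K$. Then all positions except $k,k+1$ lie in bad pairs, which is the excluded case. This proves injectivity.

Finally, an equivalence in $W$ or $\hat W$ is an equivalence in $W_a$ followed by a diagram automorphism. Such automorphisms preserve the set of finite standard parabolic subgroups. Hence the result holds in $W_a$ and for every isogeny type. Theorem 0.2 is proved.

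## 5. The number of left cells

Let $\Theta(\lambda)$ be the finite set of pairs $\theta=(\pi^0,\pi^1)$, with $\pi^j$ an $r_j$-diagram, such that:

- each bad pair is an arc of both diagrams;
- any two consecutive positions in a run form an arc of at least one diagram.

These are exactly the pairs which contain the doubles of $(x^0,x^1)$ for some $\epsilon$. Let $\Gamma_\theta$ be a left cell of $\hat W$ containing a left cell of $\hat W_\epsilon$ which carries $[x^0,\pi^0]\boxtimes[x^1,\pi^1]$.

Define $\ell(\theta)$ by giving the left end of each arc of $\pi^j$ the sign $(-1)^{r_j}$ and the right end the opposite sign. The module $M_\theta=M_{\ell(\theta)}$ is our analogue of an antispecial representation. Let $D(\theta)=\dim E_{M_\theta|_W}$. By 1.3 and 4.5, this is given by dimensions of isotypic components in the cohomology of Springer fibres. Set $m(\theta,\theta')=1$ if $\ell(\theta)$ orients both diagrams of $\theta'$, and $m(\theta,\theta')=0$ otherwise.

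**Theorem 5.1.** (a) *The map $\theta\mapsto\Gamma_\theta$ is a bijection from $\Theta(\lambda)$ to the set of equivalence classes of left cells of $\hat W$ in $\mathbf c_\lambda$.*

(b) *The matrix $(m(\theta,\theta'))$ is unitriangular. The numbers $N(\theta)$ of left cells equivalent to $\Gamma_\theta$ are the unique solution of*
$$\sum_{\theta'}m(\theta,\theta')N(\theta')=D(\theta)\qquad(\theta\in\Theta(\lambda)).$$

We first show that the class of $\Gamma_\theta$ depends only on $\theta$. Let $\Gamma_1,\Gamma_2$ be left cells of $\mathbf c_\epsilon$ carrying the same representation, and let $z$ run over $\Gamma_1\cap\Gamma_2^{-1}$. This representation is multiplicity free. By the Schur relations, $\sum_zt_{z^{-1}}t_z$ acts on each nonzero $t_{\Gamma_1}\sigma$ as $f_\sigma$. By 4.2(a) the sum is therefore a multiple of $t_{\Gamma_1}$. By positivity each $t_{z^{-1}}t_z$ equals $t_{\Gamma_1}$, and likewise $t_zt_{z^{-1}}=t_{\Gamma_2}$.

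Next, $\theta$ determines $\epsilon(i)$ unless the run of $i$ is a pair $\{k,k+1\}$ which is an arc of both diagrams. In that case, changing $\epsilon(i)$ subtracts $1$ from the first $k$ terms of one sequence and adds $1$ to the first $k$ terms of the other. The two groups $\hat W_\epsilon$ then share a subgroup $B_b\times S_k\times B_{n-b-k}$. By 4.2(c), a single left cell of this subgroup gives a $\Gamma_\theta$ for both choices.

Thus the map is well defined. It is surjective by 4.8 and 4.2(b).

We now prove triangularity. The *height* of a diagram at $K$ is the number of its arcs passing between $K$ and $K+1$; the heights determine the diagram. If $\ell$ orients $\pi$, the height at $K$ is at least the absolute value of the sum of the signs at positions $\leq K$ (including $0$ when $r=1$). Equality holds for $\ell(\theta)$ and the diagrams of $\theta$. So $m(\theta,\theta)=1$, and $m(\theta,\theta')=1$ implies that the heights of $\theta'$ are everywhere at least those of $\theta$. This is a partial order, so the matrix is unitriangular.

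Let $E=E_{M_\theta|_W}$. The rank of $t_\Gamma$ on $E$ depends only on the equivalence class of $\Gamma$ in $\hat W$, since $M_\theta$ is a $\hat W$-module. For $\Gamma=\Gamma_{\theta'}$, Lemma 1.4 and Frobenius reciprocity identify this rank with
$$\dim\mathrm{Hom}\big([x^0,\pi'^0]\boxtimes[x^1,\pi'^1],M_\theta\big).$$
By Lemma 4.6 and 4.2(b) this equals $m(\theta,\theta')$.

The columns of $m$ are distinct, so distinct $\theta'$ give inequivalent cells. This proves (a). Summing the ranks over all left cells gives (b).

## 6. Complements

**6.1.** Let $u$ be distinguished, with $g$ Jordan blocks, and let $Cat_t$ be the Catalan number. By Theorem 5.1 the number of classes of left cells is
$$Cat_{(g+1)/2}^2,\qquad Cat_{\lceil(g+1)/2\rceil}Cat_{\lceil g/2\rceil},\qquad Cat_{g/2}^2$$
for $SO_{2n+1}$, $Sp_{2n}$, $SO_{2n}$ respectively.

**6.2.** Let $G=SO_9$ and $\lambda=(5,3,1)$. Omitting the common tail, the diagrams are $P=\{01,23\}$ and $Q=\{03,12\}$. The system of Theorem 5.1 is
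$$N(QQ)=1,\qquad N(PQ)+N(QQ)=5,\qquad N(QP)+N(QQ)=5,$$
$$N(PP)+N(PQ)+N(QP)+N(QQ)=11.$$
Thus the $11$ left cells in this two-sided cell of $\tilde C_4$ fall into classes of sizes $1,4,4,2$.

**6.3.** In Theorem 3.2 the groups $\mathcal G$ and $F$ have the same order. In classical types both are elementary abelian, and in exceptional types both are symmetric groups. Hence $\mathcal G\cong F$. So for every finite two-sided cell of an affine Weyl group, $J_{\mathbf c}$ is isomorphic as a based ring to $K_F(Z\times Z)$ for an ordinary $F$-set $Z$, with no central extensions. We do not assert that this isomorphism respects the labelling of simple modules by pairs $(s,\rho)$.
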